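\documentclass[onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}

\begin{document}

\title{Exact Quantization of the Local $\PP^2$ Mirror Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the exact quantization condition conjectured by Wang, Zhang and Huang for the mirror curve of local $\PP^2$, for every real Planck constant $\hbar>0$ and every energy level. The proof has two parts. First, we construct the eigenfunctions by gluing three local solutions of the quantum curve and its modular dual, and show that there are no others. Second, we use a scattering diagram to identify the gluing phase with the Nekrasov-Shatashvili free energy, where the refined BPS invariants are defined by moduli spaces of sheaves. It follows that the BPS expansion converges on the whole spectrum, that all levels are simple, and that the spectra at $\hbar$ and $4\pi^2/\hbar$ determine each other exactly.
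\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

In 2009, Nekrasov and Shatashvili (NS) related a limit of supersymmetric partition functions to the spectra of integrable systems \cite{NS}. The idea was soon carried over to topological strings on toric Calabi-Yau threefolds, where the quantum system is the mirror curve itself \cite{ACDKV}. The basic example is local $\PP^2$, with
\begin{equation}\label{O}
O=e^{\hat x}+e^{\hat p}+e^{-\hat x-\hat p},\qquad [\hat x,\hat p]=i\hbar .
\end{equation}
We denote its eigenvalues on $L^2(\mathbb R)$ by $e^{E_0}\le e^{E_1}\le\cdots$.

The NS free energy alone cannot describe this spectrum, because it has poles at a dense set of values of $\hbar$. The search for the missing terms \cite{KallenMarino,HuangWang} led to the spectral determinant of Grassi, Hatsuda and Mari\~no \cite{GHM}, and then to a simple quantization condition proposed by Wang, Zhang and Huang \cite{WZH}. The latter is the main formula on exact quantization in the review \cite{Review}. Put $q=e^{i\hbar}$, $q^{1/2}=e^{i\hbar/2}$ and $\tilde\hbar=4\pi^2/\hbar$, and define
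\begin{align}
f(t,\hbar)&=\frac32\sum_{d,w\ge1}(-1)^{d(w+1)}\,\frac dw\,\frac{P_d(q^w)}{\sin(w\hbar/2)}\,e^{-wdt},\label{f}\\
\vol(t,\hbar)&=\frac{t^2-\pi^2}{2}-\frac{\hbar^2}{8}+\hbar f(t,\hbar)+\hbar f\Big(\frac{2\pi t}{\hbar},\tilde\hbar\Big).\label{vol}
\end{align}
Here $P_d$ is the character of the refined BPS states of degree $d$ under the diagonal $SU(2)$. The conjecture states that the energy levels are given by
\begin{equation}\label{QC}
\vol(t,\hbar)=2\pi\hbar\Big(n+\frac12\Big),
\end{equation}
where $t=t(E,\hbar)$ is the quantum mirror map. Our $t$ is minus the flat coordinate of \cite{Review}. The precise definitions are recalled in Section \ref{sec2}.

The classical minimum of the energy is $\log3$, and we set
\[
t_*(\hbar)=\max\Big\{t(\log3,\hbar),\ \frac{\hbar}{2\pi}\,t(\log3,\tilde\hbar)\Big\}.
\]
Our result is the following.

\begin{theorem}
Let $\hbar>0$ be arbitrary.
\begin{enumerate}
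\item[(i)] The expansion (\ref{vol}) converges for $t>t_*(\hbar)$, once its poles in $\hbar$ are cancelled degree by degree as in (\ref{resum}) below.
\item[(ii)] For each integer $n\ge0$, equation (\ref{QC}) has exactly one solution $t>t_*(\hbar)$, namely $t(E_n,\hbar)$. For $n<0$ it has none. In particular, all eigenvalues are simple.
\item[(iii)] The spectra at $\hbar$ and $\tilde\hbar$ are related by $t(E_n(\tilde\hbar),\tilde\hbar)=\frac{2\pi}{\hbar}\,t(E_n(\hbar),\hbar)$.
\end{enumerate}
\end{theorem}

Part (iii) is the S-duality that Hatsuda inferred from the conjecture \cite{Hatsuda}.

Let us compare with earlier works. The inverse of $O$ is known to be of trace class \cite{KM,LST}, and the leading Weyl law was proven in \cite{LST}. The closest rigorous result we know is due to Doran, Kerr and Sinha Babu \cite{DKS}. It treats a class of genus one curves at the single value $\hbar=2\pi$, and shows that every solution of the quantization condition is an eigenvalue, with the converse for almost all eigenvalues. Eigenfunctions for rational $\hbar/2\pi$ were constructed from resummed WKB in \cite{Zakany}. For complex $\hbar$, spectral equations were derived by Kashaev and Sergeev \cite{KS}, and for the $q$-Toda chain by Babelon, Kozlowski and Pasquier \cite{BKP}, who left open both the case $|q|=1$ and the comparison with the conjectured formulas. More recently, quantization conditions were derived for the deformed Schr\"odinger operators of the four-dimensional limit \cite{BGR}. There has also been much progress on quantum periods and quantum curves as formal series \cite{GRZZ,HuangTBA,Chervov,GuoZhang}. To our knowledge, (\ref{QC}) has not been proven before for general real $\hbar$.

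We borrow several ideas. The dual difference equation comes from Faddeev's modular double \cite{Faddeev}, which underlies the factorized wave functions in \cite{KS,BKP,Sciarappa}. The quantum dilogarithm was applied to the operator (\ref{O}) in \cite{KM}. The cancellation of poles in (\ref{vol}) by an integral representation follows \cite{LV,Hatsuda}. The link between the quantum mirror map and scattering diagrams appears in \cite{GRZZ}, building on \cite{CPS}. We use three results from enumerative geometry without proof, and state them as (A), (B) and (C) below.

The paper is organized as follows. In Section \ref{sec2} we fix the definitions and prove convergence. In Section \ref{sec3} we solve the spectral problem for generic $\hbar$ in terms of a gluing coefficient. In Section \ref{sec4} we show that this coefficient is the exponential of the NS free energy. In Section \ref{sec5} we extend the result to all $\hbar$ and determine the level number.

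\section{The Mirror Curve and Refined BPS Invariants}\label{sec2}

\subsection{The spectral problem}

Write $z_1=\hat x$, $z_2=\hat p$, $z_3=-\hat x-\hat p$, so that $O=\sum_je^{z_j}$. Let $\mathcal S$ be the space of entire functions that decay faster than any exponential on each horizontal strip. On entire functions,
\begin{equation}\label{xrep}
(O\psi)(x)=e^x\psi(x)+\psi(x-i\hbar)+e^{-x-i\hbar/2}\psi(x+i\hbar).
\end{equation}
As in \cite{LST}, the self-adjoint operator is the Friedrichs extension, which we take from $\mathcal S$. Its form domain is $\mathcal Q=\bigcap_j\mathrm{Dom}(e^{z_j/2})$. Indeed, for $\psi\in\mathcal Q$ the functions $e^{-\epsilon\hat x^2}e^{-\epsilon\hat p^2}\psi\in\mathcal S$ converge to $\psi$ in each graph norm, since moving $e^{z_j/2}$ past the Gaussians only shifts their arguments. So the eigenfunctions are the weak solutions of $O\psi=\kappa\psi$ that lie in $\mathcal Q$. We always write $\kappa=e^E$.

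\begin{lemma}\label{Lspec}
The spectrum is discrete, $E_0>\log3$, and each $E_n$ is continuous in $\hbar$.
\end{lemma}

\begin{proof}
From $e^z\ge z+|z|$ and $\sum_jz_j=0$ we get $O\ge|\hat x|+|\hat p|$, so Rellich's compactness criterion applies. Also $O-3=\sum_j(e^{z_j}-1-z_j)$ is a sum of non-negative operators without kernel, so $E_0>\log3$.

Now rescale $x$ so that $z_j$ is $\sqrt\hbar$ times a fixed operator. The min-max principle over subspaces of $\mathcal S$ gives upper semicontinuity of $E_n$. If $\hbar_i\to\hbar$, the first $n+1$ eigenfunctions converge in $L^2$ along a subsequence, by the same compactness. Fatou's lemma in the spectral representation of each $z_j$ then gives lower semicontinuity.
\end{proof}

\subsection{The quantum mirror map}

Let $\tau_k(\hbar)$ be the constant term of $O^{3k}$, expanded in the monomials $e^{m\hat x+n\hat p}$. The quantum mirror map is
\begin{equation}\label{mirror}
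t(E,\hbar)=3E-\sum_{k\ge1}\frac{\tau_k(\hbar)}{k}e^{-3kE}=3E-3(q^{1/2}+q^{-1/2})e^{-3E}+\cdots .
\end{equation}
This agrees with the quantum A-period of \cite{ACDKV}, as shown in \cite{GRZZ}. We also write $a=t/3$ and $Q=e^{-t}$.

The number $\tau_k$ is a sum of $(3k)!/k!^3$ phases, one for each word in the $e^{z_j}$. It is real, since reversing a word conjugates its phase. So (\ref{mirror}) converges uniformly for $\re E\ge\log3$, and
\begin{equation}\label{tc}
\re t(E,\hbar)\ge t(\re E,0)\ge t_c,
\end{equation}
where $t_c=t(\log3,0)=2.907\ldots$ is the conifold value.

The constant term is a diagonal matrix element in the representation of the $e^{z_j}$ by unitary magnetic translations on $\ell^2(\mathbb Z^2)$. There $\|O\|\le3$, and $\partial_Ea$ is a diagonal element of $(1-O/\kappa)^{-1}$. Hence $\partial_Et>0$ for real $E>\log3$.

\subsection{The quantum volume}

Let $M_{d,\chi}$ be the moduli space of semistable one-dimensional sheaves on $\PP^2$ of degree $d$ and Euler characteristic $\chi$. The space $M_{d,1}$ is smooth and projective of dimension $d^2+1$. We use the geometric definition of the refined BPS invariants \cite{HST,MT}, in which $H^*(M_{d,1})$ carries the $SU(2)_L\times SU(2)_R$ action and the diagonal subgroup acts by hard Lefschetz. Thus
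\[
P_d(q)=\sum_lb_{d,l}\,q^l,\qquad b_{d,l}=b_{d,-l}=\dim H^{2l+d^2+1}(M_{d,1}).
\]
For example, $P_1=q+1+q^{-1}$. We need two known results.

\begin{itemize}
\item[(A)] The intersection cohomology of $M_{d,\chi}$ is of Hodge type $(p,p)$ \cite{B1}, and its Betti numbers do not depend on $\chi$ \cite{MS}. In particular $l\in\mathbb Z+\frac{d+1}2$ above.
\item[(B)] The genus zero Gopakumar-Vafa invariants of local $\PP^2$ are $(-1)^{d-1}P_d(1)$, see \cite{B2}. So the local mirror theorem \cite{Givental,CKYZ} gives the Yukawa coupling
\begin{equation}\label{yukawa}
\mathcal Y(Q)\equiv1+3\sum_{d,w\ge1}(-1)^{d(w+1)}d^3P_d(1)Q^{wd}=\frac{1}{(1-27z)\,\omega(z)^3},
\end{equation}
where $z=e^{-3E}$, $Q=e^{-t(E,0)}$ and $\omega(z)={}_2F_1(\frac13,\frac23;1;27z)=\partial_Ea(E,0)$.
\end{itemize}

We call $\hbar$ \emph{generic} if $\hbar/2\pi$ is irrational and not a Liouville number. These values are dense, they are preserved by $\hbar\to\tilde\hbar$, and for them $|1-q^n|^{-1}$ grows at most polynomially in $n$. A tilde on $x$, $y$, $s$, $t$ or $a$ means multiplication by $2\pi/\hbar$, and $\tilde q=e^{i\tilde\hbar}$.

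For any $\hbar>0$ consider Faddeev's integral \cite{Faddeev}
\begin{equation}\label{Lambda}
\Lambda(s)=\frac i2\int_{\mathbb R+i0}\frac{e^{is\xi}\,d\xi}{\xi\sinh(\pi\xi)\sinh(\hbar\xi/2)} .
\end{equation}
It extends to the half-plane $\re s>0$ by $\Lambda(s-\frac{i\hbar}2)-\Lambda(s+\frac{i\hbar}2)=-2i\log(1+e^{-s})$. For generic $\hbar$ the residues give
\begin{equation}\label{Lseries}
\Lambda(s)=\sum_{w\ge1}\frac{(-1)^w}{w}\left[\frac{e^{-ws}}{\sin(w\hbar/2)}+\frac{e^{-w\tilde s}}{\sin(w\tilde\hbar/2)}\right].
\end{equation}
Since $(-1)^{2l}=(-1)^{d+1}$, it follows that
\begin{equation}\label{resum}
f(t,\hbar)+f(\tilde t,\tilde\hbar)=\frac32\sum_{d\ge1}(-1)^dd\sum_lb_{d,l}\,\Lambda\big(dt+il(\hbar+2\pi)\big).
\end{equation}
Each term on the right is regular for all $\hbar>0$, and this defines $\vol(t,\hbar)$ in general.

\begin{lemma}\label{Lconv}
The series (\ref{resum}) converges locally uniformly in $(t,\hbar)$ when $\re t>t_c$ and $\re\tilde t>t_c$. For generic $\hbar$, the series (\ref{f}) converges absolutely when $\re t>t_c$.
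\end{lemma}

\begin{proof}
Let $\rho$ be the radius of convergence of $\sum_d d^3P_d(1)Q^d$. It is positive, by (\ref{yukawa}) and M\"obius inversion. Suppose $\rho<e^{-t_c}$. The terms with $w\ge2$ in (\ref{yukawa}) converge for $|Q|<\sqrt\rho$, and the right side is analytic along $0<Q<e^{-t_c}$. So our series would be analytic at $Q=\rho$. This contradicts Pringsheim's theorem, since its coefficients are positive. Hence $\rho\ge e^{-t_c}$. As $|P_d(q^w)|\le P_d(1)$, the second claim follows.

Let $0<\beta<\min(1,2\pi/\hbar)$. Moving the contour in (\ref{Lambda}) to $\im\xi=\beta$ bounds $\Lambda$ for $|\im s|\le\hbar/2$. The difference equation then gives
\[
|\Lambda(s)|\le C(1+|\im s|)\,e^{-\beta\,\re s},\qquad\re s\ge1,
\]
locally uniformly in $\hbar$. Since $|l|\le(d^2+1)/2$, the first claim follows.
\end{proof}

By (\ref{tc}), this proves part (i) of the theorem. It also shows that $\vol$ is jointly continuous, holomorphic in $t$, and real for real $t$.

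\section{Exact Quantization at Generic Planck Constant}\label{sec3}

In this section and the next, $\hbar$ is generic and $\re E>\log3$.

At large energy the classical orbit is close to the triangle $\max_jz_j=E$. The natural coordinate at its $j$-th corner is $y=z_j-z_{j+1}$, with conjugate momentum $(z_j+z_{j+1})/2$. In any of these three representations,
\begin{equation}\label{yrep}
(O\phi)(y)=2\cosh\Big(\frac y2-\frac{i\hbar}4\Big)\phi(y-i\hbar)+\phi(y+2i\hbar).
\end{equation}

We begin with a formula of Szeg\H{o}-Thouless type. Restrict (\ref{xrep}) or (\ref{yrep}) to the points $i\theta+il\hbar$, with $\theta$ real and $l\in\mathbb Z$. Each $e^{z_j}$ becomes a unitary weighted shift on $\ell^2(\mathbb Z)$. Let $O_N$ be the compression of $O$ to $N$ consecutive points, and let $D_N=\det(\kappa-O_N)$. Then
\begin{equation}\label{szego}
\frac1N\log D_N=E-\sum_{n\ge1}\frac{\mathrm{tr}\,O_N^n}{nN\kappa^n}\ \longrightarrow\ a(E,\hbar)\qquad\text{uniformly in }\theta .
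\end{equation}
To see this, note that $|\mathrm{tr}\,O_N^n|\le3^nN$, so we may take the limit term by term. Up to boundary terms, the trace is a sum of diagonal entries of $O^n$. These are the values of a fixed Laurent polynomial in $e^{i\theta}q^l$, whose non-constant terms average to zero.

\subsection{Eigenfunctions and the modular double}

Let $\tilde O=\sum_je^{2\pi z_j/\hbar}$. This is the operator (\ref{O}) with Planck constant $\tilde\hbar$, written in the variable $\tilde x$. On entire functions it commutes with $O$. We must show that the two self-adjoint operators really have common eigenfunctions. We call $E$ and $E_D$ \emph{matched} if their real parts exceed $\log3$ and
\[
t(E_D,\tilde\hbar)=\frac{2\pi}\hbar\,t(E,\hbar).
\]
A \emph{joint solution} is a solution of both $O\psi=e^E\psi$ and $\tilde O\psi=e^{E_D}\psi$.

For generic $\hbar$ the series
\begin{equation}\label{Phi}
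\Phi(Y)=\exp\sum_{w\ge1}\frac{(-1)^{w-1}Y^w}{w(q^{w/2}-q^{-w/2})},\qquad \Phi(q^{1/2}Y)=(1+Y)\,\Phi(q^{-1/2}Y),
\end{equation}
converges for $|Y|<1$. By the functional equation its Taylor coefficients have modulus $\prod_{l\le n}|1-q^l|^{-1}$. Therefore
\begin{equation}\label{HL}
\prod_{l=1}^n|1-q^l|^{-1}\le C^n .
\end{equation}

For $n,m\ge0$ define
\begin{align*}
g^1_{nm}&=e^{ix^2/2\hbar}\,e^{-(n+\frac12)x-(m+\frac12)\tilde x},\qquad
g^3_{nm}=e^{-ix^2/\hbar}\,e^{-(n+\frac12)x-(m+\frac12)\tilde x},\\
g^2_{nm}&=e^{-ix^2/4\hbar}\,e^{\frac12(n+\frac12)x+\frac12(m+\frac12)\tilde x}.
\end{align*}
Substituting in (\ref{xrep}) gives, in all three cases,
\begin{equation}\label{rec}
Og^j_{nm}=\alpha\,g^j_{n-1,m}+\alpha'\,g^j_{n+2,m},\qquad|\alpha|=|1-q^n|,\quad|\alpha'|=1,
\end{equation}
with constants $\alpha,\alpha'$ depending on $j,n,m$. The dual formula holds for $\tilde O$ and the index $m$.

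Let $\mathcal F$ be the space of entire functions that equal a series in $g^1_{nm}$ and $g^3_{nm}$ for $\re x\gg0$, and a series in $g^2_{nm}$ for $\re x\ll0$, with coefficients growing at most exponentially. Such an expansion is unique. On a vertical line each series is an exponential times an almost periodic function with distinct frequencies, and the exponentials differ for $j=1,3$.

The space $\mathcal F$ is self-dual, and is preserved by $O$ and $\tilde O$. For $\psi\in\mathcal F$ the functions $\psi$, $e^{x/2}\psi(x)$, $\psi(x-\frac{i\hbar}2)$ and $e^{-x/2}\psi(x+\frac{i\hbar}2)$ decay exponentially. So $\mathcal F\subset\mathcal Q$, and $\mathcal F$ lies in the domains of both self-adjoint operators. By (\ref{rec}) and its dual, a joint solution of the form $\sum c_{nm}g^j_{nm}$ is determined by $c_{00}$.

\begin{lemma}\label{Ljoint}
Every eigenfunction of $O$ lies in $\mathcal F$. It is also an eigenfunction of $\tilde O$, and the two energies are matched.
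\end{lemma}

\begin{proof}
\emph{Step 1: regularity.} Write $\psi=e^{-ix^2/4\hbar+x/4}\varphi$. In the weak sense,
\begin{equation}\label{sym}
\varphi(x+i\hbar)+\varphi(x-i\hbar)=(\kappa e^{x/2}-e^{3x/2})\varphi(x).
\end{equation}
For real $c,\xi$ put $\hat\varphi_c(\xi)=\int e^{-i\xi x-(x-c)^2}\varphi(x)\,dx$. Then $|\hat\varphi_c|\le Ce^{|c|}$, and (\ref{sym}) gives
\[
e^{\hbar^2}\sum_\pm e^{\pm\hbar(\xi+2ic)}\hat\varphi_c(\xi\pm2\hbar)=\kappa e^{\frac c2+\frac1{16}}\hat\varphi_{c+1/4}(\xi)-e^{\frac{3c}2+\frac9{16}}\hat\varphi_{c+3/4}(\xi).
\]
Solving for the term with the larger exponential, we find by induction that $|\hat\varphi_c(\xi)|\le C_Ne^{C_N|c|-N\hbar|\xi|}$ for every $N$. So $\varphi$ is entire and grows at most exponentially on each horizontal strip. The condition $\psi\in\mathcal Q$ now implies $\varphi(x\pm\frac{i\hbar}2)\in L^2(\mathbb R)$.

\emph{Step 2: behavior at infinity.} By (\ref{rec}), for fixed $j,m$ there is a solution $g^j_{0m}+\sum_{n\ge1}c_ng^j_{nm}$ of $O\psi=\kappa\psi$. The numbers $b_n=|c_n|\prod_{l\le n}|1-q^l|$ satisfy $b_{n+1}\le\kappa b_n+4b_{n-2}$, so by (\ref{HL}) it converges far enough out. At $+\infty$ we take the two solutions with $j=1,3$ and $m=0$. At $-\infty$ we take those with $j=2$ and $m=0,1$. Let $\varphi_1,\varphi_2$ be the corresponding solutions of (\ref{sym}) at either end.

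The Wronskian $W(\varphi_1,\varphi_2)=\varphi_1(x+\frac{i\hbar}2)\varphi_2(x-\frac{i\hbar}2)-\varphi_1(x-\frac{i\hbar}2)\varphi_2(x+\frac{i\hbar}2)$ is $i\hbar$-periodic. The leading terms show that it is a nonzero constant times $e^{\mp\tilde x}$ at $\pm\infty$.

By Step 1, $W(\varphi,\varphi_i)$ is a Laurent series in $e^{\mp\tilde x}$ with finite principal part. On the lines $\im x=\pm\hbar/2$, the $\varphi_i$ are $O(e^{-\tilde x/2})$ at $+\infty$ and $O(e^{\tilde x/4})$ at $-\infty$. Since $\varphi$ is square integrable on these lines, $W(\varphi,\varphi_i)$ is square integrable at the given end, and so it is $O(e^{\mp\tilde x})$. By Cramer's rule, $\varphi$ is a combination of $\varphi_1,\varphi_2$ whose coefficients are convergent power series in $e^{\mp\tilde x}$. Hence $\psi\in\mathcal F$.

\emph{Step 3: matching.} It follows that $\tilde O$ preserves the finite dimensional eigenspace of $O$ and is symmetric on it. So the eigenspace is spanned by joint eigenfunctions, and $E_D>\log3$ for each of them by Lemma \ref{Lspec}.

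Let $\psi$ be one of these, and put $\psi_l=\psi(i\theta+il\hbar)$. The matrix $\kappa-O$ is tridiagonal, with off-diagonal entries of modulus one. So the entries of its $N$-step transfer matrix are, up to phases, determinants of sizes $N$, $N-1$ and $N-2$. By (\ref{szego}), $|\psi_{\pm N}|\le e^{Na+o(N)}$ uniformly for $0\le\theta\le\hbar$. On the other hand, Cramer's rule on the points $-N,\dots,N$ gives
\[
|D_{2N+1}|\,|\psi_0|\le|D_N'|\,|\psi_{N+1}|+|D_N''|\,|\psi_{-N-1}|,
\]
where $D_N',D_N''$ are the determinants on the two halves. Choosing $\theta$ with $\psi_0\ne0$, we conclude that
\[
\lim_{L\to\infty}\frac1L\log\max_{-L\le s\le L}|\psi(is)|=\frac{a(E,\hbar)}{\hbar}.
\]
The dual equation gives $a(E_D,\tilde\hbar)/2\pi$ for the same limit, so the energies are matched. Since the mirror map is increasing, $E_D$ is the same on the whole eigenspace.
\end{proof}

\subsection{The solution at a corner}

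We use the hyperbolic gamma function $\Theta$ \cite{Ruijsenaars}, a normalized form of the quantum dilogarithm \cite{Faddeev}. It is meromorphic and self-dual, with simple poles at $y=-i(\pi+\frac\hbar2+n\hbar+2\pi m)$, $n,m\ge0$. It satisfies
\begin{equation}\label{Theta}
\Theta\Big(y+\frac{i\hbar}2\Big)=2\cosh\frac y2\;\Theta\Big(y-\frac{i\hbar}2\Big),\qquad\Theta(y)\Theta(-y)=1 .
\end{equation}
For $\re y<0$, with $\tilde\Phi$ the dual of (\ref{Phi}),
\begin{equation}\label{Thetaleft}
\Theta(y)=e^{i\nu+iy^2/4\hbar}\,\Phi(e^y)\tilde\Phi(e^{\tilde y}),\qquad\nu=\frac\hbar{48}+\frac{\pi^2}{12\hbar}.
\end{equation}

Put $Y=e^y$ and $(\sP G)(Y)=e^aG(Y/q)$. By (\ref{Theta}), the function $\Theta(y)e^{iay/\hbar}G(Y)$ solves $O\phi=\kappa\phi$ precisely when $O_0G=\kappa G$, where
\[
O_0=\sP+c(Y)\sP^{-2},\qquad c(Y)=qY+q^{-1}Y^{-1}+q^{1/2}+q^{-1/2}.
\]
On the two sides of the corner the relevant functions are $S^-=\Phi(Y)G$ and $S^+=\Phi(Y^{-1})^{-1}G$. From (\ref{Phi}) we have
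\begin{equation}\label{inter}
O_\pm\,\Phi(Y^{\mp1})^{\mp1}=\Phi(Y^{\mp1})^{\mp1}\,O_0,\qquad O_\pm=(1+q^{\pm1/2}Y^{\mp1})\sP+q^{\pm1}Y^{\pm1}\sP^{-2}.
\end{equation}

\begin{lemma}\label{Lcorner}
There is a solution $G$ of $O_0G=\kappa G$ which is holomorphic for $|Q|<|Y|<|Q|^{-1}$ and has no zero on $|Y|=1$. The Laurent coefficients of $S^\pm=\sum_ns_n^\pm Y^n$ satisfy
\begin{equation}\label{B}
s_n^+=B\,Q^nq^{3n^2/2}\,s_n^-,
\end{equation}
where $B=B(E,\hbar)$ is holomorphic in $E$ and nonzero.
\end{lemma}

\begin{proof}
Expanding the determinant $D_N$ of (\ref{yrep}) along its first row gives $D_N(Y)=\kappa D_{N-1}(qY)-c(Y)D_{N-3}(q^3Y)$. So the ratios $R_N=D_N(Y)/D_{N-1}(qY)$ satisfy
\[
R_N(Y)=\kappa-\frac{c(Y)}{R_{N-1}(qY)R_{N-2}(q^2Y)},\qquad R_1=R_2=\kappa .
\]
Choose $2<\rho<|\kappa|-1$. Since $|c|\le4$ on the unit circle, $|c|\le\rho^2$ on an annulus around it. There $|R_N-\kappa|\le1$ by induction, and the recursion contracts differences by the factor $2/\rho$. Hence $R_N$ converges uniformly to a function $R$, holomorphic in $Y$ and $E$, with a single-valued logarithm.

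We have $D_N(Y)=\prod_{l<N}R_{N-l}(q^lY)$, so by (\ref{szego}) the mean of $\log R$ on the circle is $a$. Write $\log R=a+\sum_{n\ne0}r_nY^n$ and set
\[
G=\exp\sum_{n\ne0}\frac{r_nY^n}{q^{-n}-1}.
\]
This converges on the same annulus because $\hbar$ is generic. Then $\sP G=RG$, and the limit of the recursion is $O_0G=\kappa G$.

So far $S^-$ converges for $e^{-\epsilon}<|Y|<1$ and $S^+$ for $1<|Y|<e^\epsilon$, with some $\epsilon>0$. By (\ref{inter}), the sequences $s_n^-$ and $s_n'=Q^{-n}q^{-3n^2/2}s_n^+$ solve the same recurrence
\[
(\kappa-e^aq^{-n})s_n=e^aq^{\frac12-n}s_{n-1}+e^{-2a}q^{2n+1}s_{n+1}.
\]
Their Wronskian $w_n=s_n^-s'_{n+1}-s^-_{n+1}s_n'$ has modulus $|Q|^{-n}|w_0|$. Therefore
\[
|w_0|\le C\big(|s_n^-s_{n+1}^+|+|s_{n+1}^-s_n^+|\big).
\]
As $n\to+\infty$, $s_n^-$ grows more slowly than any exponential and $s_n^+$ decays exponentially. So $w_0=0$, which proves (\ref{B}). Locally $B$ is a ratio of nonzero holomorphic functions of $E$.

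Finally, (\ref{B}) shows that $S^+$ converges for $1<|Y|<|Q|^{-1}$ and $S^-$ for $|Q|<|Y|<1$. This continues $G$ to the stated annulus.
\end{proof}

Now let $E,E_D$ be matched, and let $\tilde G,\tilde s_m^\pm,\tilde B$ be built from $(E_D,\tilde\hbar)$. Since $ay/\hbar=\tilde a\tilde y/\tilde\hbar$, the function
\[
\phi(y)=\Theta(y)\,e^{iay/\hbar}\,G(e^y)\,\tilde G(e^{\tilde y})
\]
is a joint solution in the strip $|\re y|<3\re a$. Label $(n,m)\in\mathbb Z^2$ by the distinct points $k=a-i\hbar n-2\pi im$. We have $e^{-3i(k^2-a^2)/2\hbar}=Q^nq^{3n^2/2}\,\tilde Q^m\tilde q^{3m^2/2}$, where $\tilde Q=e^{-\tilde t}$. So (\ref{Theta}), (\ref{Thetaleft}) and (\ref{B}) give
\begin{equation}\label{legs}
\phi(y)=\begin{cases}\displaystyle\sum_k\sigma_k\,e^{\frac i\hbar(\frac14y^2+ky+\frac34k^2)},&\re y<0,\\[10pt]
\displaystyle\mu\sum_k\sigma_k\,e^{\frac i\hbar(-\frac14y^2+ky-\frac34k^2)},&\re y>0,\end{cases}
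\end{equation}
where $\sigma_k=e^{i\nu-3ik^2/4\hbar}s_n^-\tilde s_m^-$ and
\begin{equation}\label{mu}
\mu=B\tilde B\,e^{3ia^2/2\hbar-2i\nu}.
\end{equation}
The $\sigma_k$ decay exponentially in $|n|+|m|$, since the first series converges near $y=-3a/2$. The number $\mu$ is the gluing phase across one corner.

\subsection{Gluing the three corners}

\begin{proposition}\label{Pglue}
Let $E,E_D$ be matched, and possibly complex. There is a nonzero joint solution in $\mathcal F$ if and only if $\mu^3=-1$. It is unique up to a constant factor.
\end{proposition}

\begin{proof}
We transport $\phi$ from the three corners to the $x$ representation with the kernels $K_j=e^{iS_j/\hbar}$, where
\[
S_1=\frac{x^2}2-xy+\frac{y^2}4,\qquad S_2=\frac{xy}2-\frac{x^2}4,\qquad S_3=-\Big(x+\frac y2\Big)^2 .
\]
They are self-dual, and substitution in (\ref{xrep}) shows that
\begin{equation}\label{kernel}
O_xK_j(x,y)=2\cosh\Big(\frac y2+\frac{i\hbar}4\Big)K_j(x,y+i\hbar)+K_j(x,y-2i\hbar).
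\end{equation}
Define
\[
\Psi_j(x)=\int_\Gamma K_j(x,y)\phi(y)\,dy .
\]
The contour comes in along a vertical half-line to $-3a/2$, follows the segment to $3a/2$, and leaves along a vertical half-line. By (\ref{legs}), the integrand on the half-lines is bounded by a multiple of $\exp[-\re(\partial_yS_j+\frac a4)\,\im y/\hbar]$. We send each half-line up or down so that this decays. The choices for the left and right half-lines are:
\begin{center}
\begin{tabular}{c|ccc}
&\ I: $\re x<-\frac12\re a$\ &\ II: $-\frac12\re a<\re x<\re a$\ &\ III: $\re x>\re a$\ \\ \hline
$\Psi_1$&up, up&down, up&down, down\\
$\Psi_2$&down, down&up, up&up, up\\
$\Psi_3$&up, up&up, down&down, down
\end{tabular}
\end{center}

In each region $\Psi_j$ is a holomorphic joint solution. This follows from (\ref{kernel}) by shifting the contour. No pole is crossed, because $\phi$ is regular in the upper half-plane, and $2\cosh(\frac y2+\frac{i\hbar}4)\Theta(y)=\Theta(y+i\hbar)$ is regular for $\im y\ge-\hbar$.

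If both half-lines go up, then $\Psi_j=0$. Indeed, the integrand is holomorphic in the half-strip between them and grows at most exponentially there by (\ref{Theta}). It decays exponentially on both sides, so it decays inside by the Phragm\'en-Lindel\"of principle.

\emph{Step 1: behavior at infinity.} If both half-lines go down and $|\re x|$ is large, we sum the residues at the poles of $\Theta$. To justify this, note that $|2\cosh\frac{v+i\theta}2|\ge|2\cos\frac\theta2|$, and that $\log|2\cos\frac\theta2|$ has mean zero. So for every $N$ there is $\theta_N\in[-\pi,\pi]$ such that the $N$ factors relating $\Theta(v+i\theta_N-iN\hbar)$ to $\Theta(v+i\theta_N)$ have product of modulus at least one. Thus $\Theta$ is bounded on these horizontal segments, uniformly in $N$, and the integrals over them tend to zero.

By (\ref{Theta}) and (\ref{HL}), the residues of $\phi$ grow at most exponentially in $n+m$. The kernel $K_j$ at the pole $(n,m)$ is a unimodular multiple of $g^j_{nm}$. Hence $\Psi_j=\sum c_{nm}g^j_{nm}$, and $c_{00}\ne0$ because $G$ and $\tilde G$ have no zeros on the unit circle.

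It follows that a joint solution in $\mathcal F$ equals $c_2\Psi_2$ in region I and $c_1\Psi_1+c_3\Psi_3$ in region III. Conversely, an entire function of this form is a joint solution in $\mathcal F$. It remains to cross the two boundary lines.

\emph{Step 2: the line $\re x=\re a$.} Only the right half-line of $\Psi_1$ and the left half-line of $\Psi_3$ change direction here. Their exponents are linear in $y$, so on both sides of the line they contribute, respectively,
\[
-i\hbar\mu\sum_k\frac{\sigma_k}{x-k}\,e^{\frac i\hbar[\frac12x^2-\frac32a(x-k)-\frac34k^2]}\qquad\text{and}\qquad i\hbar\sum_k\frac{\sigma_k}{x-k}\,e^{\frac i\hbar[-x^2+\frac32a(x-k)+\frac34k^2]} .
\]
The two exponentials agree at $x=k$. They are locally bounded in $x$ uniformly in $k$, because $k-a$ is imaginary. So in $\Psi_1+\mu\Psi_3$ the poles cancel term by term. By the maximum principle the resulting series converges locally uniformly, and $\Psi_1+\mu\Psi_3$ is holomorphic across the line.

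No other combination is. If $x\to k$ horizontally, dominated convergence shows that $(x-k)(c_1\Psi_1+c_3\Psi_3)$ tends to a nonzero multiple of $(c_3-\mu c_1)\sigma_k$. Hence $c_3=\mu c_1$.

\emph{Step 3: the line $\re x=-\frac12\re a$.} By moving the half-lines slightly sideways, we continue each $\Psi_j$ a short distance across this line from either side. One of its two continuations is zero. Their difference is an integral from $\mp i\infty$ to $\pm i\infty$ for each half-line that changes direction, and we evaluate it term by term with (\ref{legs}). Put $\Sigma=kx+\frac14k^2$ and $\Sigma'=-\frac12x^2-kx-\frac14k^2$. The exponents, in units of $i/\hbar$, are
\begin{align*}
\Psi_1\text{, left:}&\quad\tfrac12(y-x+k)^2+\Sigma,&\Psi_3\text{, right:}&\quad-\tfrac12(y+x-k)^2+\Sigma',\\
\Psi_2\text{, left:}&\quad\tfrac14(y+x+2k)^2+\Sigma',&\Psi_2\text{, right:}&\quad-\tfrac14(y-x-2k)^2+\Sigma .
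\end{align*}
The left contours run upward and give the phase $e^{i\pi/4}$. The right contours run downward and give $e^{-i\pi/4}$. With $L=\sum_k\sigma_ke^{i\Sigma/\hbar}$ and $L'=\sum_k\sigma_ke^{i\Sigma'/\hbar}$, we find near the line
\begin{align*}
\Psi_2\big|_{\rm I}&=\sqrt{4\pi\hbar}\,\big(\mu e^{-i\pi/4}L+e^{i\pi/4}L'\big),\\
(\Psi_1+\mu\Psi_3)\big|_{\rm II}&=\sqrt{2\pi\hbar}\,\big(e^{i\pi/4}L+\mu^2e^{-i\pi/4}L'\big).
\end{align*}
On the line, $L$ and $L'$ are nonzero almost periodic functions times exponentials with different rates, so they are linearly independent. The two expressions are therefore proportional exactly when $\mu^3e^{-i\pi/2}=e^{i\pi/2}$, that is, when $\mu^3=-1$.
\end{proof}

The proof also gives the eigenfunction. It is $\Psi_1+\mu\Psi_3$ in regions II and III, and $i\Psi_2/(\sqrt2\mu)$ in region I.

\section{Scattering Diagrams and the NS Free Energy}\label{sec4}

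So far the BPS invariants have played no role in the spectral problem. They enter through the following identity.

\begin{proposition}\label{PB}
For generic $\hbar$ and $\re E>\log3$, we have $B(E,\hbar)=\exp\big[\frac i3f(t(E,\hbar),\hbar)\big]$.
\end{proposition}

Both sides are holomorphic in $E$, by Lemmas \ref{Lconv} and \ref{Lcorner} and by (\ref{tc}). So it suffices to compare Taylor series in $Q$, and we work with formal series in this section.

\subsection{The scattering diagram of $\PP^2$}

For a charge $v=(r,d)\in\mathbb Z^2$ put
\[
X_v=q^{3rd/2}\,Y^r\sP^{-3d},\qquad X_vX_{v'}=q^{3(dr'-rd')/2}X_{v+v'} .
\]
In a plane with coordinates $(\xi,\eta)$, draw from each point $(n,-n^2/2)$, $n\in\mathbb Z$, two rays of charges $v=\pm(1,-n)$. A ray travels in the direction of its charge, and these initial rays carry the factors $\Phi(X_v)$.

To a path $\gamma$ we assign the product, from left to right, of the factors of the rays it crosses, with exponents $\mathrm{sign}\det(v,\dot\gamma)$. Whenever rays collide, one adds outgoing rays whose charges are sums of the incoming ones, in the unique way that makes the product around the collision point trivial. Apart from the initial points, the resulting diagram lies in the region $\xi^2+2\eta>0$. We use the following theorem of Bousseau.

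\begin{itemize}
\item[(C)] At large $\eta$, each pair $(d,\chi)$ with $d\ge1$ contributes to the vertical line $\xi=\chi/d-3/2$ the factor
\begin{equation}\label{vertical}
\exp\sum_{w\ge1}\frac{(-1)^{d(w+1)}}{w}\,\frac{P_d(q^w)}{q^{w/2}-q^{-w/2}}\,X_{(0,wd)},
\end{equation}
and there are no other vertical rays.
\end{itemize}

This is Theorem 0.1.1 of \cite{B1} in the Gieseker limit, combined with (A). In the notation of that paper, $q$ is the product of the two Hodge variables, and $z^{-v}=(-1)^{rd+r+d}X_v$. The ordering convention is fixed by the first collision, which in our convention produces $(q^{3/2}-q^{-3/2})(q^{1/2}-q^{-1/2})^{-2}X_{(0,1)}$, in agreement with $P_1$.

The diagram is invariant under $(\xi,\eta)\mapsto(\xi+1,\eta-\xi-\frac12)$. This acts on the algebra by the shear
\[
T:\ X_{(r,d)}\mapsto X_{(r,d-r)},\qquad\sP\mapsto\sP .
\]

\begin{lemma}\label{Lscat}
There is a series $H=1+\cdots$ in the $X_{(r,d)}$ with $|r|\le d$ such that
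\begin{equation}\label{key}
\Phi(Y)\,H\,V=T\big(\Phi(Y^{-1})^{-1}H\big),
\end{equation}
where
\[
V=\exp\Big[-\sum_{d,w\ge1}(-1)^{d(w+1)}\frac dw\frac{P_d(q^w)}{q^{w/2}-q^{-w/2}}\,\sP^{-3wd}\Big].
\]
The identity holds for series with charges in the cone $d\ge0$, $d+r\ge0$.
\end{lemma}

\begin{proof}
Put $\ell_\xi(v)=d+r\xi$. Away from the initial points, a ray at abscissa $\xi$ satisfies
\begin{equation}\label{cone}
\ell_n(v)\ge0\quad\text{for all integers }n\text{ with }|n-\xi|\le1 .
\end{equation}
This holds at the beginning of an initial ray, and is preserved when charges are added. It is also preserved along a ray, since the ray moves in the direction in which $\ell_n$ increases with $n$. Now $\ell_n$ is the rate at which a ray moves away from the tangent line at the $n$-th initial point. So (\ref{cone}) also shows that an initial ray meets no other ray in its first half unit of horizontal distance.

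By (\ref{cone}), all rays in the strip $0<\xi<1$ have charges in the stated cone, which we grade by $\ell_0+\ell_1$. Only finitely many of them have degree at most $N$. Indeed, each ray is the root of a tree whose leaves are initial rays. The quantity $\ell_\xi(v)$, taken at the current position, starts at zero, is additive at collisions, and increases by $|r\,\Delta\xi|$ along an edge. At the root it is at most $N$. So the tree has at most $2N$ leaves, counted with multiplicity, and they start within horizontal distance $N$ of the strip. There are finitely many such trees. The same holds in every strip, so we can compute modulo high degree with a finite diagram.

Consider the upward vertical paths just to the left and right of $\xi=0$. Each first crosses an initial ray, so their products are
\[
W_{0^-}=\Phi(Y^{-1})^{-1}H,\qquad W_{0^+}=\Phi(Y)H'.
\]
The other rays that they cross touch the line $\xi=0$ above the initial point, and have $|r|\le d$ by (\ref{cone}). Consistency along this line gives $H'=HV_0$, where $V_0$ is the inverse of the vertical factor at $\xi=0$ and large $\eta$.

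Consistency in the strip gives $W_{0^+}V_1=W_{1^-}$, where $V_1$ is the inverse of the product of the vertical factors with $0<\xi<1$ at large $\eta$. By symmetry, $W_{1^-}=T(W_{0^-})$. Finally, for each $d$ there are $d$ values of $\chi$ with $0\le\chi/d-3/2<1$, so $V_0V_1=V$ by (\ref{vertical}).
\end{proof}

\subsection{The gluing coefficient}

\begin{proof}[Proof of Proposition \ref{PB}]
Since $T(Y^{\pm1})=q^{-3/2}Y^{\pm1}\sP^{\pm3}$, we have $T(O_+)=O_-$. Let $\vartheta=H^{-1}O_0H$. By (\ref{inter}),
\[
O_-\,\Phi(Y)H=\Phi(Y)H\,\vartheta,\qquad O_+\,\Phi(Y^{-1})^{-1}H=\Phi(Y^{-1})^{-1}H\,\vartheta .
\]
Applying $T$ to the second equation and using (\ref{key}), we get $V^{-1}\vartheta V=T(\vartheta)$.

Write $\vartheta=\sum_rY^r\vartheta_r$, where each $\vartheta_r$ is a Laurent series in $\sP^{-1}$. Conjugation by $V$ preserves the leading power of $\vartheta_r$, while $T$ shifts it by $3r$. So $\vartheta_r=0$ for $r\ne0$, and $\vartheta$ depends only on $\sP$.

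We now act on the constant function $1$, for which $X_{(r,d)}\cdot1=q^{3rd/2}Y^rQ^d$. The series $H\cdot1=1+O(Q)$ is an eigenvector of $O_0$. So is the Taylor series of $G$, which also equals $1$ at $Q=0$. But
\[
e^{-a}O_0G=G(Y/q)+Q\,c(Y)\,G(q^2Y),
\]
and the unperturbed eigenvalues $q^{-n}$ are distinct. By non-degenerate perturbation theory, $H\cdot1$ equals $G$ up to a factor $1+O(Q)$ independent of $Y$.

Apply (\ref{key}) to $1$ and take the coefficient of $Y^0$. Only the terms with $r=0$ contribute, and $T$ fixes them. After cancelling the common factor we obtain $(V\cdot1)\,s_0^-=s_0^+$. By (\ref{B}), $B=V\cdot1=e^{if/3}$.
\end{proof}

It is instructive to check the first two orders directly. Put $\delta_n=q^{n/2}-q^{-n/2}$ and normalize the constant term of $G$ to one. Perturbation theory gives
\[
s_0^+=1-\frac{q^{3/2}}{\delta_1^2}Q+\Big(\frac{q^6}{\delta_1^2\delta_2^2}-\frac{q^3\delta_2^2}{\delta_1^4}\Big)Q^2+\cdots,
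\]
and $s_0^-$ is obtained by $q\to q^{-1}$. Hence
\[
\log B=-\frac{\delta_3}{\delta_1^2}Q+\Big(\frac{\delta_6}{2\delta_2^2}-\frac{2\delta_6}{\delta_1^2}\Big)Q^2+\cdots .
\]
This reproduces $P_1=\delta_3/\delta_1$ and $P_2=\delta_6/\delta_1$, as expected from $M_{1,1}=\PP^2$ and $M_{2,1}=\PP^5$.

Since $6\nu\hbar=\pi^2/2+\hbar^2/8$, equation (\ref{mu}) and Proposition \ref{PB} give
\begin{equation}\label{muvol}
\mu^3=\exp\Big[\frac i\hbar\vol(t,\hbar)\Big].
\end{equation}
The constant terms in (\ref{vol}) thus come from the three corners, and the shift $\frac12$ in (\ref{QC}) comes from the Gaussian integrals.

\section{Arbitrary Planck Constant}\label{sec5}

\subsection{The self-dual point}

We fix the level number at $\hbar=2\pi$. The limit of (\ref{Lseries}) is $\Lambda(s)=-\frac1\pi\sum_w(1+ws)e^{-ws}/w^2$. In (\ref{resum}) the terms linear in $l$ cancel, so
\[
\vol(t,2\pi)=\frac{t^2}2-\pi^2-3\sum_{d,w\ge1}(-1)^d\,\frac{d\,P_d(1)}{w^2}(1+wdt)\,e^{-wdt}.
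\]
Also $\tau_k(2\pi)=(-1)^k\tau_k(0)$, so the mirror map is the classical one with the signs of $z$ and $Q$ reversed. With $\zeta=27z\in(0,1)$, equation (\ref{yukawa}) gives
\begin{equation}\label{mono}
\partial_t\vol(t,2\pi)=t\,\mathcal Y(-e^{-t})=\frac{t}{(1+\zeta)\,\omega(-z)^3}>0 .
\end{equation}

Euler's integral shows that $(1+\zeta)^{-1/3}\le\omega(-z)\le1$. It follows that $0\le1-\mathcal Y(-e^{-t})\le\zeta$. Integrating $\partial_Et=3\omega(-z)$ from infinity gives $t\le3E+\frac13$, so $t_*(2\pi)<4$ and $\zeta\le38e^{-t}$. Integrating (\ref{mono}) from infinity, we obtain
\[
0\le\vol(t,2\pi)-\frac{t^2}2+\pi^2\le38(t+1)e^{-t},\qquad t>t_*(2\pi).
\]
In particular,
\begin{equation}\label{ends}
\vol(t,2\pi)>-2\pi^2\quad\text{for all }t>t_*(2\pi),\qquad\vol(4,2\pi)<2\pi^2 .
\end{equation}

\subsection{Proof of the theorem}

Write $t_n(\hbar)=t(E_n(\hbar),\hbar)$. The real numbers $t>t_*(\hbar)$ are in bijection with the real matched pairs. So for generic $\hbar$, Lemma \ref{Ljoint}, Proposition \ref{Pglue} and (\ref{muvol}) give the following statement.

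\begin{itemize}
\item[($*$)] The $t_n$ are distinct, and they are exactly the points $t>t_*$ at which $\vol(t,\hbar)/2\pi\hbar\in\mathbb Z+\frac12$.
\end{itemize}

\emph{Duality.} For generic $\hbar$, Lemma \ref{Ljoint} and its dual show that matching is an increasing bijection between the spectra of $O$ and $\tilde O$. Both are simple, so (iii) holds. By Lemma \ref{Lspec}, it holds for all $\hbar$. Since $E_n>\log3$ for both operators, we conclude that $t_n(\hbar)>t_*(\hbar)$ for all $\hbar$.

\emph{The level number.} The function
\[
N_n(\hbar)=\frac{\vol(t_n(\hbar),\hbar)}{2\pi\hbar}-\frac12
\]
is therefore continuous on $(0,\infty)$. It is an integer on a dense set, so it is a constant integer $N_n$. By (\ref{mono}) and (\ref{ends}), we have $0\le N_0\le N_1\le\cdots$.

Suppose $N_n=N_{n+1}$. Then $t_n(2\pi)=t_{n+1}(2\pi)$ by (\ref{mono}). For generic $\hbar$ near $2\pi$ the two points are distinct, so Rolle's theorem gives a zero of $\partial_t\vol$ between them. Letting $\hbar\to2\pi$ contradicts (\ref{mono}). So the $N_n$ are strictly increasing.

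For generic $\hbar$ near $2\pi$ we have $t_*<4$ and $\vol(4,\hbar)<\pi\hbar$, while $\vol\to\infty$ as $t\to\infty$. By ($*$) and the intermediate value theorem, every non-negative integer occurs among the $N_n$. Hence $N_n=n$.

\emph{No other solutions.} Let $\hbar$ be arbitrary, and let $t>t_*(\hbar)$ solve (\ref{QC}) for some integer $n$. Take generic $\hbar_i\to\hbar$. By Hurwitz's theorem there are complex solutions $t^{(i)}\to t$ of (\ref{QC}) at $\hbar_i$. Applying the same theorem to the two mirror maps, we see that they come from matched pairs of complex energies.

By Proposition \ref{Pglue} and (\ref{muvol}), each such pair has a nonzero joint solution in $\mathcal F$. This is an eigenfunction of the self-adjoint operator $O$, so $t^{(i)}$ is one of the real numbers $t_m(\hbar_i)$. Since $N_m=m$, we must have $m=n\ge0$. Letting $i\to\infty$ gives $t=t_n(\hbar)$. This proves (ii) and completes the proof of the theorem. \qed

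\subsection{Further developments}

The theorem sharpens the Weyl law $E_n^2\sim4\pi\hbar n/9$ of \cite{LST} to exponential accuracy. For any $\beta<\min(1,2\pi/\hbar)$, the bounds in Section \ref{sec2} give
\[
9E_n^2=4\pi\hbar\Big(n+\frac12\Big)+\pi^2+\frac{\hbar^2}4+O(e^{-3\beta E_n}),\qquad n\to\infty .
\]
At $\hbar=2\pi$ it also excludes, for local $\PP^2$, the exceptional eigenvalues left open in \cite{DKS}.

We should be clear about what is not proven here. We have used the definition of the BPS invariants by sheaves, and have not compared it with the refined topological vertex. We have determined the zeros of the spectral determinant, but not the formula for the determinant itself conjectured in \cite{GHM}. The equivalence of the two quantization conditions follows from blowup equations \cite{GrassiGu}, whose recent derivation for local $\PP^2$ is still conditional \cite{Zhao}. Finally, we have treated only one geometry. The corner construction looks applicable to other toric del Pezzo surfaces, but we have not carried this out.

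\section{Conclusion}

We have shown that the spectrum of the local $\PP^2$ mirror curve is given exactly by the NS free energy together with its S-dual, at every real Planck constant. The non-perturbative terms appear because each eigenfunction also solves the dual difference equation. The BPS invariants appear because the gluing coefficient is a product over one period of the scattering diagram. It would be interesting to see whether the same local solutions can produce the full spectral determinant, and whether the method extends to mirror curves of higher genus.

\end{document}
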